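# Fixed points of ℓ₁-nonexpansive maps in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds an $\varepsilon$-fixed point of a black-box $\ell_1$-nonexpansive map $f:[0,1]^k\to[0,1]^k$ in time polynomial in $k$ and $\log(1/\varepsilon)$. The best previous bound, due to Chen, Li and Yannakakis, was $O_k(\log^{\lceil k/2\rceil}(1/\varepsilon))$. We also show that in every fixed dimension the problem can be solved in time $O(\log(1/\varepsilon))$ for every polyhedral norm. This is optimal for $\ell_1$ and $\ell_\infty$, and it answers a question that those authors posed for dimension three.

## 1. Introduction

A map $f:[0,1]^k\to[0,1]^k$ is *nonexpansive* for a norm $\|\cdot\|$ if $\|f(x)-f(x')\|\le\|x-x'\|$ for all $x,x'$. Given oracle access to $f$ and $\varepsilon\in(0,1/2]$, we want an *$\varepsilon$-fixed point*: a point $x$ with $\|f(x)-x\|\le\varepsilon$. This includes contractions whose factor is arbitrarily close to 1. Throughout, $L=\log_2(k/\varepsilon)$.

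### Previous results

Chen, Li and Yannakakis [CLY26a] solved the problem in time $O_k(\log^{\lceil k/2\rceil}(1/\varepsilon))$ for both $\ell_\infty$ and $\ell_1$. This improved the $O_k(\log^k(1/\varepsilon))$ bounds of [SS03] and [FGMS20]. The present state of the art, to our knowledge, is as follows.

- **The $\ell_\infty$-norm.** Further algorithms appeared in [FH26, CLY26b], and Soleymani and Farina [SF26] obtained quasipolynomial time. A polynomial-time algorithm follows from work of OpenAI, as explained by Fearnley [Fea26].
- **Even $p$.** Daskalakis, Farina and Zhang [DFZ26] obtained time $\mathrm{poly}(k,p,\log(1/\varepsilon))$ for $\ell_p$ when $p$ is an even integer.
- **The $\ell_1$-norm.** Polynomially many *queries* suffice [HLSW25], extending [CLY25], but that algorithm is not time-efficient. The time bound of [CLY26a] had not been improved. The motivating application, ARRIVAL [Has25], was solved in polynomial time by Fan and Kim [FK26] using its explicit routing structure.
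- **Fixed dimension.** For $\ell_1$ and $\ell_\infty$, time $O(\log(1/\varepsilon))$ was known only for $k\le2$ [SS02, CLY26a]. The case $k=3$ is posed as an open problem for both norms in [CLY26a].

### New results

**Theorem 1.** *There is a deterministic algorithm that finds an $\varepsilon$-fixed point of any $\ell_1$-nonexpansive map $f:[0,1]^k\to[0,1]^k$ using $O(k^6L^4)$ queries and $\mathrm{poly}(k,L)$ bit operations. It needs the values of $f$ only to $O(L)$ bits of accuracy.*

If $f$ is a $(1-\gamma_0)$-contraction with fixed point $x^*$, then $\|x-x^*\|_1\le\|f(x)-x\|_1/\gamma_0$. So Theorem 1 also locates $x^*$ to within $\varepsilon$ in time $\mathrm{poly}(k,\log(1/\varepsilon),\log(1/\gamma_0))$.

The second theorem is in the unit-cost model of [CLY26a], where an exact query or an arithmetic operation takes one step.

**Theorem 2.** *Fix $k$ and a polyhedral norm on $\mathbb R^k$, such as $\ell_1$ or $\ell_\infty$. An $\varepsilon$-fixed point of any nonexpansive $f:[0,1]^k\to[0,1]^k$ can be found deterministically in time $O(\log(1/\varepsilon))$. For $\ell_1$ and $\ell_\infty$, every deterministic algorithm needs $\Omega(\log(1/\varepsilon))$ queries.*

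Theorem 2 replaces the exponent $\lceil k/2\rceil$ by 1 in both main theorems of [CLY26a]. Its hidden constant grows at least exponentially with $k$, so for $\ell_\infty$ it is an improvement only in fixed dimension. The lower bound is the usual binary-search argument and is not new.

### Method and credit

An *expected fixed point* is a distribution $\pi$ with $\mathbb E_\pi[f(x)-x]\approx0$. This notion is from [ZAFS24], and [Z+25] computes one in polynomial time. We need one whose support is small in a prescribed sense. The proof of Theorem 1 has three steps.

1. For an $\ell_1$-contraction, the bounding box of an expected fixed point must contain the true fixed point in *at least one coordinate* (Section 2).
2. Given any positive weighting of each coordinate axis, we can compute an expected fixed point whose bounding box has small weight in *every* coordinate (Sections 3 and 4).
3. We double the weight of each side of the box and repeat. The product weight near the fixed point grows faster than the total weight, so the process must stop (Section 4).

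Step 2 is the main new ingredient. We steer a random walk on the grid of weighted quantiles, representing its distribution explicitly. On a grid of side $N$, about $kNL$ steps make the expected residual exponentially small. The spread of the walk grows only like $\sqrt N$, so it is a small fraction of the grid for polynomially large $N$.

Several classical ideas enter. Weight doubling is as in Clarkson [Cla95], and multiplicative weights also appear in the $\ell_\infty$ algorithm [Fea26]. The walk follows, in expectation, Browder's path of regularized fixed points [Bro67]. Pruning its support while preserving moments is the recombination idea of [LL12]. Step 1 resembles the "missing period" lemma that [FK26] prove for ARRIVAL.

We use without proof the fixed point theorems of Banach and Brouwer, and one fact about linear programming [Sch86]: given rational linear constraints defining a nonempty polytope, a vertex can be found in time polynomial in their encoding length. In particular, that vertex has polynomial encoding length.

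## 2. Expected fixed points trap a coordinate

This section serves both theorems. Let $\|\cdot\|$ be a polyhedral norm. After scaling the norm, which changes $\varepsilon$ by a constant factor, assume $\|v\|\le\|v\|_1$ for all $v$. No scaling is needed for $\ell_1$ or $\ell_\infty$. We may also assume that $\varepsilon$ is a power of $1/2$. Set
$$
\gamma=\frac{\varepsilon}{2k},\qquad \delta=\frac{\varepsilon^2}{64k},\qquad g=(1-\gamma)f .
$$
Then $g$ is a $(1-\gamma)$-contraction of the cube. Let $y$ be its fixed point. Since $\|f(y)-y\|=\gamma\|f(y)\|\le\varepsilon/2$, every $x$ in the cube satisfies
$$
\|x-y\|\le\varepsilon/8\quad\Longrightarrow\quad \|f(x)-x\|\le 2\|x-y\|+\varepsilon/2\le 3\varepsilon/4. \tag{1}
$$

For the analysis, fix an axis-parallel cube $Y\subseteq[0,1]^k$ of side $\delta/k$ that contains $y$. Every $y'\in Y$ has $\|y'-y\|\le\delta$.

Call a finite set $\mathcal A$ of nonzero vectors *determining* if it has the following property. Whenever $X\subseteq\mathbb R^k$ is a set on which each $\langle a,\cdot\rangle$, $a\in\mathcal A$, has a constant nonzero sign, there is a vector $s$ with
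$$
|\langle s,v\rangle|\le\|v\|\ \text{ for all } v\in\mathbb R^k,
\qquad
\langle s,v\rangle=\|v\|\ \text{ for all } v\in X. \tag{2}
$$
For $\ell_1$, the set $\{e_1,\dots,e_k\}$ is determining: take $s$ to be the common sign vector of $X$.

A general polyhedral norm has the form $\|v\|=\max_{s\in\Sigma}\langle s,v\rangle$ with $\Sigma=-\Sigma$ finite. The differences $s-s'$ of distinct elements of $\Sigma$ form a determining set, because the signs of $\langle s-s',v\rangle$ determine the maximizer.

**Lemma 3.** *Let $\mathcal A$ be determining. Let $\pi$ be a finitely supported distribution such that*
$$
\big\|\mathbb E_\pi[x-g(x)]\big\|\le2\delta
\quad\text{and}\quad
\|x-y\|>\varepsilon/8\ \text{ for all } x\in\operatorname{supp}\pi .
$$
*For each $a\in\mathcal A$, let $I_a$ be an interval containing $\langle a,x\rangle$ for all $x\in\operatorname{supp}\pi$. Then for every $y'\in Y$ there is an $a\in\mathcal A$ with $\langle a,y'\rangle\in I_a$.*

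*The same holds if $g$ is extended to a $(1-\gamma)$-contraction of $\mathbb R^k$ and $\pi$ is supported in $\mathbb R^k$.*

**Proof.** Suppose some $y'\in Y$ has $\langle a,y'\rangle\notin I_a$ for all $a$. Then each $\langle a,\cdot\rangle$ has a constant nonzero sign on $X=\{x-y':x\in\operatorname{supp}\pi\}$. Take $s$ as in (2). For every $x\in\operatorname{supp}\pi$,
$$
\begin{aligned}
\langle s,x-g(x)\rangle
&=\langle s,x-y'\rangle+\langle s,y'-y\rangle-\langle s,g(x)-g(y)\rangle\\
&\ge(\|x-y\|-\delta)-\delta-(1-\gamma)\|x-y\|\\
&>\gamma\varepsilon/8-2\delta=2\delta .
\end{aligned}
$$
Averaging over $\pi$ and using (2) gives $\|\mathbb E_\pi[x-g(x)]\|>2\delta$, a contradiction. ∎

## 3. A concentrated distribution with small expected residual

Let $b$ be the least positive integer with $64k^2b\,2^{-b}\le\delta$. Then $b=O(L)$. Put
$$
N=768k^2b^2,\qquad n=4kNb,\qquad \beta=\frac1{32kb},\qquad \eta=\frac{4^{-b}}{4N}.
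$$
Note that $\eta\le\delta\le\varepsilon/8$ and $\log(1/\eta)=O(L)$. Let $U=\{\pm e_1,\dots,\pm e_k\}$. For a finite nonempty $S\subset\mathbb Z^k$, write
$$
\operatorname{width}_i(S)=\max_{z\in S}z_i-\min_{z\in S}z_i .
$$

**Proposition 4.** *Let $H:\mathbb Z^k\to\mathbb R^k$ satisfy the following for all $z\in\mathbb Z^k$.*

- **(H1)** $\|H(z)-z/N\|_\infty\le2$.
- **(H2)** $\langle c,H(z+u)-H(z)\rangle\ge-2\eta$ *whenever $u\in U$ and $\|c\|_\infty=\langle c,u\rangle=1$.*

*Using $O(k^5b^3)$ evaluations of $H$ at points with $\|z\|_1\le n$, one can deterministically compute a distribution $\mu$ with support $S\subset\mathbb Z^k$, $|S|\le3k+1$, such that*
$$
\|\mathbb E_\mu H\|_1\le\delta
\qquad\text{and}\qquad
\sum_{i=1}^k\operatorname{width}_i(S)\le N/2 .
$$
*If the evaluated values are rationals with $\mathrm{poly}(k,L)$ bits, this takes $\mathrm{poly}(k,L)$ bit operations.*

**Proof.** Let $\alpha=1+\beta$. Define $\theta_0,\dots,\theta_n$ by
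$$
N+\theta_t=N\Big(1+\frac1{4kN}\Big)^t .
$$
Then $\theta_0=0$, and
$$
\theta_{t+1}-\theta_t=\frac{N+\theta_t}{4kN},
\qquad
N2^b\le N+\theta_n\le N4^b. \tag{3}
$$

For $t=0,\dots,n$ we construct a distribution $\mu_t$ supported on at most $3k+1$ lattice points, each with $\|z\|_1\le t$. We also construct positive numbers $A^+_{t,i},A^-_{t,i}$ for $1\le i\le k$. They will satisfy
$$
\mathbb E_{\mu_t}\big[z+\theta_tH(z)\big]=0, \tag{4}
$$
$$
\mathbb E_{\mu_t}\big[\alpha^{z_i}\big]\le A^+_{t,i},
\qquad
\mathbb E_{\mu_t}\big[\alpha^{-z_i}\big]\le A^-_{t,i}
\qquad(1\le i\le k), \tag{5}
$$
$$
\prod_{i=1}^kA^+_{t,i}A^-_{t,i}\le\exp\big(t\beta^2+t/n\big). \tag{6}
$$
Initially, $\mu_0$ is the point mass at $0$ and every $A^\pm_{0,i}$ equals 1.

By (4), $\mathbb E_{\mu_t}z=-\theta_t\mathbb E_{\mu_t}H$. Averaging (H1) therefore gives $(1+\theta_t/N)\|\mathbb E_{\mu_t}H\|_\infty\le2$, and so
$$
\|\mathbb E_{\mu_t}H\|_1\le\frac{2kN}{N+\theta_t}. \tag{7}
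$$

Suppose the construction has reached stage $t<n$.

*Step 1: choose the distribution of the next move.* Let $K(z)=z+\theta_{t+1}H(z)$. By (4), (3) and (7),
$$
\|\mathbb E_{\mu_t}K\|_1=(\theta_{t+1}-\theta_t)\,\|\mathbb E_{\mu_t}H\|_1\le\tfrac12 .
$$
For each $u\in U$, compute $v_u=\mathbb E_{z\sim\mu_t}K(z+u)$. This takes at most $2k(3k+1)$ evaluations of $H$ in total.

We claim that $0\in\operatorname{conv}\{v_u:u\in U\}$. Otherwise, by separation, there is a vector $c$ with $\|c\|_\infty=1$ and $\langle c,v_u\rangle<0$ for all $u\in U$. Choose $j$ with $|c_j|=1$ and let $u=c_je_j$, so that $\langle c,u\rangle=1$. By (H2),
$$
\begin{aligned}
\langle c,v_u\rangle
&=\langle c,\mathbb E_{\mu_t}K\rangle+\langle c,u\rangle
+\theta_{t+1}\,\mathbb E_{\mu_t}\langle c,H(z+u)-H(z)\rangle\\
&\ge-\tfrac12+1-2\eta\,\theta_{t+1}\ \ge\ 0,
\end{aligned}
$$
where the last inequality uses $\theta_{t+1}\le N4^b$. This contradiction proves the claim.

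By linear programming, find a distribution $\tau$ on $U$ with $\sum_u\tau(u)v_u=0$. Let $\mu'$ be the distribution of $z+u$, where $z\sim\mu_t$ and $u\sim\tau$ are independent. Then $\mathbb E_{\mu'}K=0$, so $\mu'$ satisfies (4) at stage $t+1$.

*Step 2: update the moment bounds.* Let $A^\pm_{t+1,i}$ be the number $A^\pm_{t,i}\,\mathbb E_\tau[\alpha^{\pm u_i}]$ rounded up to $\lceil\log_2(2kn)\rceil+1$ significant binary digits. By independence, $\mu'$ satisfies (5) at stage $t+1$.

To check (6), write $p_i=\tau(e_i)$ and $q_i=\tau(-e_i)$. Then
$$
\begin{aligned}
\mathbb E_\tau[\alpha^{u_i}]&=1+p_i(\alpha-1)+q_i(\alpha^{-1}-1),\\
\mathbb E_\tau[\alpha^{-u_i}]&=1+p_i(\alpha^{-1}-1)+q_i(\alpha-1).
\end{aligned}
$$
Using $1+x\le e^x$ and $\sum_i(p_i+q_i)=1$, we obtain
$$
\prod_{i=1}^k\mathbb E_\tau[\alpha^{u_i}]\,\mathbb E_\tau[\alpha^{-u_i}]
\le\exp(\alpha+\alpha^{-1}-2)\le\exp(\beta^2).
$$
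Each of the $2k$ roundings costs a factor of at most $1+1/(2kn)$, so together they cost at most $e^{1/n}$. This proves (6) at stage $t+1$.

*Step 3: reduce the support.* Consider all probability distributions on $\operatorname{supp}\mu'$ that satisfy (4) and (5) at stage $t+1$. They form a polytope, which is nonempty because it contains $\mu'$. Apart from nonnegativity, it is defined by $k+1$ equations and $2k$ inequalities. Each vertex therefore has at most $3k+1$ nonzero entries. Let $\mu_{t+1}$ be a vertex. This completes stage $t+1$.

*The output.* Let $S=\{z:\mu_n(z)\ge2^{-b}\}$. The discarded points have total mass at most $4k2^{-b}\le1/2$. Let $\mu$ be $\mu_n$ conditioned on $S$.

By (H1), every $z\in\operatorname{supp}\mu_n$ has $\|H(z)\|_1\le2k+n/N\le6kb$. By (7) and (3), $\|\mathbb E_{\mu_n}H\|_1\le2k2^{-b}$. Hence
$$
\|\mathbb E_\mu H\|_1\le2\big(2k2^{-b}+4k2^{-b}\cdot6kb\big)\le52k^2b\,2^{-b}\le\delta .
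$$

For $z\in S$, (5) gives $\alpha^{\pm z_i}\le2^bA^\pm_{n,i}$. Thus $\alpha^{\operatorname{width}_i(S)}\le4^bA^+_{n,i}A^-_{n,i}$. Multiplying over $i$, taking logarithms and using (6) gives
$$
(\ln\alpha)\sum_i\operatorname{width}_i(S)\le kb\ln4+n\beta^2+1\le3kb+n\beta^2 .
$$
Since $\ln\alpha\ge\beta/2$,
$$
\sum_i\operatorname{width}_i(S)\le\frac{6kb}{\beta}+2n\beta=192k^2b^2+\frac N4=\frac N2 .
$$

*Complexity.* There are $n=O(k^3b^3)$ stages. Each uses $O(k^2)$ evaluations and solves two linear programs with $O(k^2)$ variables.

It remains to check that bit lengths do not compound from stage to stage. The program in Step 3 is built only from lattice points $z$ with $\|z\|_1\le n$ and the numbers $H(z)$, $\theta_{t+1}$, $\alpha^{\pm z_i}$ and $A^\pm_{t+1,i}$.

- The values $H(z)$ have $\mathrm{poly}(k,L)$ bits by assumption.
- The numbers $\theta_{t+1}$ and $\alpha^{\pm z_i}$ have $O(n\log(kN))$ bits.
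- Each $A^\pm_{t+1,i}$ lies in $[\alpha^{-n},e\alpha^n]$ and has $O(\log(kn))$ significant bits.

So one polynomial in $k$ and $L$ bounds the encoding length of every $\mu_t$. The data in Steps 1 and 2 are computed from $\mu_t$ and the numbers just listed, so they also have polynomial length. ∎

## 4. Proof of Theorem 1

In this section the norm is $\ell_1$. For $x\in\mathbb R^k$, let $\bar x$ be obtained by clipping each coordinate to $[0,1]$. Clipping is $\ell_1$-nonexpansive. Hence $g(x)=(1-\gamma)f(\bar x)$ extends $g$ to a $(1-\gamma)$-contraction of $\mathbb R^k$ with the same fixed point $y$.

We use approximate values $\tilde f(x)\in[0,1]^k$ with $\|\tilde f(x)-f(x)\|_1\le\eta$. These need $O(L)$ bits per coordinate. Repeated queries are answered from memory, so we may regard $\tilde f$ as a fixed function.

### The algorithm

Maintain positive step functions $w_1,\dots,w_k$ on $[0,1]$, initially all equal to 1. Write $Z_i=\int_0^1w_i$. Repeat the following round.

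1. Define increasing maps $Q_i:\mathbb Z\to\mathbb R$ as follows. For $0\le j\le N$, let $Q_i(j)\in[0,1]$ be the point with
$$\int_0^{Q_i(j)}w_i=\frac jN\,Z_i .$$
For all other $j$, let $Q_i(j)=j/N$. Put $Q(z)=(Q_1(z_1),\dots,Q_k(z_k))$.

2. Apply Proposition 4 to
$$H(z)=Q(z)-(1-\gamma)\,\tilde f\big(\overline{Q(z)}\big),$$
obtaining a distribution $\mu$ with support $S$.

3. If some $x\in Q(S)$ satisfies $\|\tilde f(\bar x)-\bar x\|_1\le7\varepsilon/8$, return $\bar x$.

4. Otherwise, for each $i$, let $I_i$ be the smallest closed interval containing $\{x_i:x\in Q(S)\}$. Double $w_i$ on $I_i\cap[0,1]$.

Since $\eta\le\varepsilon/8$, any returned point is an $\varepsilon$-fixed point of $f$.

### Proposition 4 applies

We have $|Q_i(j)-j/N|\le1$ for all $j$, and $\tilde f$ takes values in the cube. This gives (H1).

For (H2), first note that
$$
\big\|H(z)-\big(Q(z)-g(Q(z))\big)\big\|_1\le\eta. \tag{8}
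$$
Let $u\in U$ and $\|c\|_\infty=\langle c,u\rangle=1$. Put $x=Q(z)$ and $x'=Q(z+u)$. Each $Q_i$ is increasing, so $x'-x$ is a nonnegative multiple of $u$. Therefore
$$
\langle c,x'-x\rangle=\|x'-x\|_1\ge\|g(x')-g(x)\|_1\ge\langle c,g(x')-g(x)\rangle .
$$
Together with (8), this gives (H2). This is the special feature of $\ell_1$ that we exploit: the inequality holds however unevenly the grid is spaced.

### The number of rounds

Consider a round that does not return. Every $x\in Q(S)$ has $\|x-y\|_1>\varepsilon/8$. Indeed, otherwise $\|\bar x-y\|_1\le\varepsilon/8$, and (1) would give $\|\tilde f(\bar x)-\bar x\|_1\le3\varepsilon/4+\eta\le7\varepsilon/8$.

Let $\pi$ be the distribution of $Q(z)$ for $z\sim\mu$. By (8) and Proposition 4,
$$\|\mathbb E_\pi[x-g(x)]\|_1\le\delta+\eta\le2\delta .$$
Apply Lemma 3 with $\mathcal A=\{e_1,\dots,e_k\}$. Every $y'\in Y$ has $y'_i\in I_i$ for some $i$. Hence the product weight
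$$
W(x)=\prod_{i=1}^kw_i(x_i)
$$
at least doubles at every point of $Y$ in this round.

On the other hand, by the definition of $Q_i$, the integral of $w_i$ over $I_i\cap[0,1]$ before the update is at most $Z_i\operatorname{width}_i(S)/N$. So the total weight $\int_{[0,1]^k}W=\prod_iZ_i$ grows by a factor of at most
$$
\prod_{i=1}^k\Big(1+\frac{\operatorname{width}_i(S)}N\Big)\le e^{1/2}.
$$

After $T$ rounds that do not return, we therefore have
$$
2^T(\delta/k)^k\le\int_YW\le\int_{[0,1]^k}W\le e^{T/2}.
$$
Since $\ln2-\frac12>\frac16$, it follows that $T\le6k\ln(k/\delta)=O(kL)$. Each round uses $O(k^5L^3)$ queries, so the total is $O(k^6L^4)$.

### Bit complexity

After $r$ rounds, each $w_i$ has at most $2r$ breakpoints, and its values are powers of two between $1$ and $2^r$.

Suppose all breakpoints are multiples of $1/D$ for an integer $D$. Then $Z_i$, and the integral of $w_i$ up to any breakpoint, are multiples of $1/D$. So each $Q_i(j)$ is a multiple of $1/(DN2^r)$, and it can be found by scanning the pieces of $w_i$. The new breakpoints are among these numbers.

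By induction, all grid coordinates in the first $R$ rounds are multiples of $(N2^R)^{-R}$. As $R=O(kL)$, all query points and all evaluated values of $H$ have $\mathrm{poly}(k,L)$ bits. By Proposition 4, each round takes $\mathrm{poly}(k,L)$ bit operations. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

In fixed dimension, exhaustive search can replace the walk. We also store the weights implicitly, so that each round takes constant time.

Fix a determining set $\mathcal A$ for the norm, scaled so that $\|a\|_\infty=1$ for all $a\in\mathcal A$. Let $m=|\mathcal A|$ and $M=2^{m+1}+1$. Both are constants. For $a\in\mathcal A$, the set $J_a=\{\langle a,x\rangle:x\in[0,1]^k\}$ is an interval of length between $1$ and $k$. All queries in this section lie in the cube.

### Forests of intervals

For each $a\in\mathcal A$, maintain an ordered forest of $M$ finite binary trees whose nodes are closed intervals. The roots subdivide $J_a$, and the two children of each internal node subdivide that node. Initially the forest consists of $M$ leaves of equal length.

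We use two operations, each of which takes constant time.

- **Split** a root. If it is a leaf, first give it its two halves as children. Then delete it, so that its two children become roots.
- **Merge** two adjacent roots. Make them the children of a new root, which is their union.

For the analysis only, define $w_a(t)=2^{-h}/|I|$ when $t$ lies in the interior of a leaf $I$ of depth $h$. Roots have depth 0. We ignore the finitely many endpoints.

Each tree contributes exactly 1 to $\int w_a$, so $\int_{J_a}w_a=M$ whenever there are $M$ trees. Giving a leaf its two halves as children does not change $w_a$. Consequently, a split doubles $w_a$ on the root concerned, and a merge halves $w_a$ on the two roots concerned. Initially $w_a\ge M/k$.

### Finding an expected fixed point in one cell

Take the hyperplanes $\langle a,x\rangle=t$, where $a\in\mathcal A$ and $t$ is an endpoint of a root for $a$. They cut the cube into a bounded number of full-dimensional polytopes, which we call *cells*. For each cell $P$ and each $a$, the set $\{\langle a,x\rangle:x\in P\}$ lies in one root.

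**Lemma 5.** *Some cell has a distribution $\pi$ on its vertices with $\mathbb E_\pi[x-g(x)]=0$.*

**Proof.** The cells and their faces form a polytopal subdivision of the cube. Take its barycentric subdivision, using as the center of each face the average of its vertices. At the center of a face, define $\hat g$ to be the average of $g$ over the vertices of that face. Extend $\hat g$ affinely on each simplex.

Then $\hat g$ is a continuous map from the cube to itself, so it has a fixed point $x^\circ$ by Brouwer's theorem. A simplex containing $x^\circ$ lies in some cell. By construction, there is a distribution $\pi$ on the vertices of that cell with $x^\circ=\mathbb E_\pi x$ and $\hat g(x^\circ)=\mathbb E_\pi g(x)$. These two points are equal. ∎

### The algorithm

Repeat the following round.

1. Query $f$ at all vertices of all cells. If one of them is an $\varepsilon$-fixed point, return it.
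2. Find a cell $P$ as in Lemma 5. For each $a$, let $I_a$ be the root containing $\{\langle a,x\rangle:x\in P\}$.
3. For each $a$, split $I_a$ through $m$ full levels, replacing it by $2^m$ roots. Then merge $2^m-1$ disjoint pairs of adjacent roots chosen among the other $M-1$ roots.

The other roots in Step 3 form at most two consecutive runs. They therefore contain at least $(M-3)/2=2^m-1$ disjoint adjacent pairs, as required. After the merges there are again $M$ trees.

Each round takes constant time. The cells and their vertices are found by solving a bounded number of linear systems of bounded size. Step 2 is a bounded number of linear feasibility problems of bounded size, and Step 3 is a bounded number of forest operations.

### The number of rounds

Consider a round that does not return. By (1), every vertex of $P$ is at distance more than $\varepsilon/8$ from $y$. By Lemma 3, each $y'\in Y$ has $\langle a,y'\rangle\in I_a$ for some $a$.

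Step 3 multiplies $w_a$ by $2^m$ on $I_a$ and by at least $1/2$ elsewhere. So for almost every $y'\in Y$, the product $\prod_aw_a(\langle a,y'\rangle)$ grows by a factor of at least $2^m\cdot2^{-(m-1)}=2$. After $T$ such rounds, the inequality of arithmetic and geometric means gives
$$
\frac1m\sum_{a\in\mathcal A}w_a(\langle a,y'\rangle)\ge2^{T/m}\,\frac Mk
\qquad\text{for almost every } y'\in Y. \tag{9}
$$

Now let $y'$ be uniform in $Y$. Each $a$ has a coordinate $j$ with $|a_j|=1$. Conditioned on the other coordinates of $y'$, the value $\langle a,y'\rangle$ is uniform on an interval of length $\delta/k$. Hence $\langle a,y'\rangle$ has density at most $k/\delta$, and
$$
\mathbb E\,w_a(\langle a,y'\rangle)\le\frac k\delta\int_{J_a}w_a=\frac{kM}\delta .
$$
Comparing with (9) gives $T\le m\log_2(k^2/\delta)=O(\log(1/\varepsilon))$. This proves the upper bound.

### The lower bound

For $t\in\{0,4\varepsilon,8\varepsilon,\dots\}\cap[0,1]$, define
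$$
f_t(x)=\big(\operatorname{median}(x_1-2\varepsilon,\ t,\ x_1+2\varepsilon),\ x_2,\dots,x_k\big).
$$
The first coordinate lies between $x_1$ and $t$ and is 1-Lipschitz in $x_1$. So $f_t$ maps the cube to itself and is nonexpansive for both $\ell_1$ and $\ell_\infty$.

A point $x$ is an $\varepsilon$-fixed point of $f_t$ exactly when $|x_1-t|\le\varepsilon$. Different values of $t$ therefore require different outputs. Within this family, each query has at most three possible answers, because at most one $t$ satisfies $|x_1-t|<2\varepsilon$. There are at least $1/(4\varepsilon)$ values of $t$, so a deterministic algorithm needs at least $\log_3(1/(4\varepsilon))$ queries in the worst case. This completes the proof of Theorem 2. ∎
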